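\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\tA}{\widetilde A}
\newcommand{\tu}{\widetilde u}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\mi}{mi}
\DeclareMathOperator{\hmi}{hmi}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\lSFT}{lSFT}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\wind}{wind}
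\DeclareMathOperator{\codim}{codim}

\title{Reeb orbits, negative discrepancies and the Milnor fillings of the standard sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The link of a normal isolated singularity is a contact manifold. McLean defined an invariant of the link from the Conley--Zehnder indices of its Reeb orbits, and showed that it equals twice the minimal discrepancy when the latter is non-negative. We prove this formula for every value of the minimal discrepancy, including $-\infty$. We also prove that, in every dimension, a normal isolated singularity whose link is contactomorphic to the standard sphere is a smooth point. McLean proved this in complex dimension three and reduced the general case to a conjecture of Shokurov. Our proof does not need that conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

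\section{Introduction}

Let $A\subset\C^N$ be a normal affine variety of dimension $n\ge2$ with an isolated singularity at the origin $o$. We allow $o$ to be a smooth point. A small sphere about $o$ cuts out a closed manifold $L_A\subset A$, the {\bf link}. When $n=2$, Mumford \cite{Mum} proved that the link is a sphere only if $A$ is smooth at $o$. Brieskorn \cite{Bri} showed that this fails in higher dimensions. However, the complex tangencies of $L_A$ form a contact structure $\xi_A$, which depends only on the germ of $A$ \cite{Var}. One calls $A$ a {\bf Milnor filling} of $(L_A,\xi_A)$. The link of $\C^n$ is the {\bf standard contact sphere}, and one can ask whether it has a singular Milnor filling.

McLean \cite{McL} approached this question through the minimal discrepancy. Suppose that $A$ is {\bf numerically $\Q$-Gorenstein}, that is, $c_1(\xi_A)$ is torsion. Then the minimal discrepancy $\md(A)\in\Q_{\ge-1}\cup\{-\infty\}$ is defined. A trivialization $\tau$ of a power of the canonical bundle of the link gives each Reeb orbit $\gamma$ a Conley--Zehnder index $\CZ(\gamma)\in\Q$, which is independent of $\tau$ if $H^1(L_A;\Q)=0$. Let $P_\gamma$ be the linearized return map on $\xi_A$, and put
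\[
\lSFT(\gamma):=\CZ(\gamma)-\tfrac12\dim\ker(P_\gamma-\mathrm{id})+n-3 .
\]
For a contact form $\alpha$ defining $\xi_A$ with its coorientation, let $\mi(\alpha)$ be the infimum of $\lSFT(\gamma)$ over its Reeb orbits. The {\bf highest minimal SFT index} is $\hmi(L_A,\xi_A):=\sup_\alpha\mi(\alpha)$. Assuming $H^1(L_A;\Q)=0$, McLean proved that
\begin{equation}\label{eq:easy}
\hmi(L_A,\xi_A)\ge2\md(A)
\end{equation}
always holds \cite[Theorem 5.23]{McL}, that equality holds if $\md(A)\ge0$, and that $\hmi(L_A,\xi_A)<0$ otherwise \cite[Theorem 1.1]{McL}. This leaves the invariant undetermined for all non-canonical singularities. Li and Zhou \cite{LZ1} later treated isolated Fano cone singularities. For these they compute $\md(A)$ from a single conic contact form and, given a Liouville filling with torsion first Chern class, from symplectic homology.

Our first main theorem covers the whole range.

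\begin{theorem}\label{thm:main}
Let $A$ have a normal isolated singularity which is numerically $\Q$-Gorenstein, with $H^1(L_A;\Q)=0$. Then
\[
\hmi(L_A,\xi_A)=2\md(A)\quad\text{in }\ \Q\cup\{-\infty\}.
\]
\end{theorem}

This follows from (\ref{eq:easy}) and the next theorem, which has no hypothesis on $H^1$.

\begin{theorem}\label{thm:upper}
Let $A$ have a normal isolated singularity which is numerically $\Q$-Gorenstein. Fix any $\tau$ and any contact form $\alpha$.
\begin{itemize}
\item If $\md(A)\ge-1$, then $\alpha$ has a Reeb orbit with $\lSFT(\gamma)\le2\md(A)$.
\item If $\md(A)=-\infty$, then $\mi(\alpha)=-\infty$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:klt}
Under the hypotheses of Theorem \ref{thm:main}, $A$ is log terminal if and only if $\hmi(L_A,\xi_A)>-2$, and numerically log canonical if and only if $\hmi(L_A,\xi_A)>-\infty$. If $A$ is any isolated log terminal singularity, then every normal Milnor filling of its link is log terminal and has the same minimal discrepancy.
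\end{corollary}

Our second main theorem extends Mumford's theorem to all dimensions.

\begin{theorem}\label{thm:sphere}
Let $A$ have a normal isolated singularity at $o$, of any dimension $n\ge 2$. If $(L_A,\xi_A)$ is contactomorphic to the standard contact sphere, then $A$ is smooth at $o$.
\end{theorem}

The case $n=3$ is a conjecture of Seidel, proved in \cite[Corollary 1.2]{McL}. For larger $n$, McLean showed that the statement would follow from Shokurov's conjecture \cite{Sho} that $\md(A)=n-1$ only at smooth points. De Fernex and Tu \cite{dFT} proved both statements when the exceptional divisor of the normalized blowup of $o$ has a generically reduced component. The inequality $\md(A)\le n-1$ was proved for isolated Fano cones in \cite{LZ2}, and in general in the recent preprint \cite{Lan}, but neither paper settles the case of equality. We do not prove Shokurov's conjecture either. The proof of Theorem \ref{thm:sphere} uses more about the sphere than the value of $\hmi$.

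Several ideas here come from earlier work. Starting from a small disk transverse to a carefully chosen exceptional divisor is McLean's idea. We force such a disk to break by turning on a large Hamiltonian, following Hofer and Viterbo \cite{HV}. Our finite dimensional model for disks through $o$ is an analytic version of the theorem of Grinberg--Kazhdan and Drinfeld \cite{GK,Dri}; spaces of such disks were studied in \cite{KN}. Reading discrepancies as codimensions goes back to \cite{EMY}. The use of an evaluation map of degree one is modelled on \cite{McD} and \cite{CMS}.

The paper is organized as follows. Section \ref{sec:basic} fixes notation and sketches the proofs. Section \ref{sec:disks} studies holomorphic disks in the singular space $A$. Section \ref{sec:floer} sets up our moduli spaces and proves compactness. Theorems \ref{thm:main} and \ref{thm:upper} are proved in Section \ref{sec:below}, and Theorem \ref{thm:sphere} in Section \ref{sec:sphere}. Appendix \ref{app} deals with transversality.

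\section{Basic Notions and a Sketch of the Proof}\label{sec:basic}

\subsection{Basic notions}

From now on $A$ is numerically $\Q$-Gorenstein. Write $B_\delta$ for the intersection of $A$ with the closed ball of radius $\delta$. After shrinking and rescaling, we may assume that $A\setminus\{o\}$ is smooth and that $|z|^2$ has no critical points on $B_1\setminus\{o\}$. All our maps will have image in $B_1$. Let $J_0$ be the complex structure, let $\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$, and let $\omega=d\lambda$.

The Liouville field of $\lambda$ on $A\setminus\{o\}$ is the gradient of $|z|^2/4$ and has length at most $|z|/2$. Its backward flow therefore exists for all time and tends to $o$. So for every contact form $\alpha$, a punctured neighborhood of $o$ is identified with $(0,r_0]\times L_A$ in such a way that $\lambda=r\alpha$. We put $r(o)=0$.

By Hironaka's theorem there is an ideal $\mathfrak a=(G_0,\dots,G_M)$, vanishing only at $o$, whose blowup $\pi:\tA\to A$ is smooth and has simple normal crossing exceptional divisor $E_1\cup\dots\cup E_l$. Thus $\tA\subset A\times\mathbb P^M$, and $\mathfrak a$ pulls back to the ideal of $\sum\nu_iE_i$ with all $\nu_i>0$. The {\bf discrepancies} are the unique rational numbers $a_i$ for which
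\[
K:=\sum a_iE_i
\]
has the same degree as $K_{\tA}$ on every curve in $\pi^{-1}(o)$. We have $\md(A)=\min a_i$ if all $a_i\ge-1$, and $\md(A)=-\infty$ otherwise. See \cite[Section 3]{McL} for these facts.

We regard $\tau$ as a nowhere zero smooth section of the $\ell$th power of the canonical bundle over $B_1\setminus\{o\}$. All indices are computed with $\tau$.

\begin{lemma}\label{lem:chern}
Let $\tu$ map a compact oriented surface to $\pi^{-1}(B_1)$, with boundary disjoint from $\pi^{-1}(o)$. Then the Chern number of $\tu^*K_{\tA}^{\otimes\ell}$ relative to $\tau$ is $\ell\,K\cdot\tu$.
\end{lemma}

\begin{proof}
The Chern class relative to $\tau$ lies in $H^2(\tA,\tA\setminus\pi^{-1}(o);\Q)$, so it is dual to a combination of the $E_i$. This combination has the same degree as $\ell K_{\tA}$ on exceptional curves. By uniqueness of the $a_i$ it is $\ell K$.
\end{proof}

We now single out one divisor. If $\md(A)\ge-1$, consider those $E_i$ with $a_i=\md(A)$. Otherwise consider those with $a_i<-1$. Among them, let $E$ be one for which $\nu_i$ is smallest. Write $\nu$ for this value of $\nu_i$, write $a_E$ for the discrepancy of $E$, and put
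\[
b:=1+a_E .
\]

\begin{lemma}\label{lem:choice}
If $d_1,\dots,d_l\ge0$ are integers with $0<\sum d_i\nu_i<\nu$, then $\sum d_i(1+a_i)>b$.
\end{lemma}

\begin{proof}
If $d_i>0$ then $\nu_i<\nu$, so $E_i$ is not among the divisors considered. In the first case this gives $1+a_i>b\ge0$. In the second it gives $1+a_i\ge0>b$.
\end{proof}

For a path $\Psi$ in $\mathrm{Sp}(2k)$ starting at the identity, put $\mu^-(\Psi):=\CZ(\Psi)-\frac12\dim\ker(\Psi(1)-\mathrm{id})$. We use two standard facts. First, $\mu^-(\Psi)\le\CZ(\Psi')$ for all $\Psi'$ close to $\Psi$ \cite[Corollary 4.9]{McL}. Second, $\mu^-$ differs by at most $k$ from the mean index, which is homogeneous under iteration \cite{SZ}.

\subsection{Sketch of the proof}

We work in the singular space $A$, keeping the complex structure $J_0$ near $o$. A family of disks avoiding $o$ may converge to a disk through $o$. We show that this only happens in real codimension two, whatever the signs of the discrepancies. Hence it makes sense to count disks which avoid $o$, or which meet it only at their center and in a prescribed way.

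Take a small disk in $\tA$ transverse to $E$, and make it rigid by a boundary condition. Now turn on a Hamiltonian which is adapted to $\alpha$ and very large away from $o$, over a growing part of the domain. Eventually there are no solutions, so the disk must break into a plane and a cap. They meet along a single Reeb orbit, and the dimension formula for the cap bounds its index. This proves Theorem \ref{thm:upper}.

For the standard sphere we can arrange that only one orbit is available. The count of disks is then a product of two integers, a count of caps and a count of planes. Since the count of disks is $1$, the count of caps is $\pm1$. We repeat the argument for disks centered at a smooth point $y$, using the same caps. The planes through $y$ can be counted in $\C^n$, and we find that there is exactly one holomorphic disk centered at $y$. By normality this disk varies holomorphically with $y$, even at $o$. Sliding along the disks then embeds the germ $(A,o)$ in a smooth germ of the same dimension.

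\section{Holomorphic Disks Through the Singularity}\label{sec:disks}

\subsection{Conditions and their weights}

Let $D\subset\C$ be a closed round disk. Let $\cH$ be the Banach algebra of holomorphic functions on $D$ of class $W^{2,2}$. A {\bf disk} is an element of $\cH^N$ with image in the interior of $B_1$. A {\bf zero} of a map to $A$ is a point sent to $o$.

A {\bf frame} consists of a linear map $p=(p_1,\dots,p_n):\C^N\to\C^n$ and a regular function $\phi$ on $A$ such that:
\begin{enumerate}
\item $\phi(o)=0$, and $p|_A$ is a local biholomorphism where $\phi\ne0$;
\item the vector fields $W_j:=\phi\,\partial/\partial p_j$ extend to regular vector fields on $\tA$ which vanish on $\pi^{-1}(o)$.
\end{enumerate}
For each point of $A\setminus\{o\}$ there is a frame with $\phi\ne0$ at that point: arrange (1) first, and then replace $\phi$ by a high power. Since $A$ is normal, each $W_j$ is a derivation of $\mathcal O(A)$. It therefore extends to a polynomial vector field on $\C^N$ tangent to $A$.

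A disk $u$ is {\bf framed} if, for some frame, $\phi\circ u$ does not vanish on $\partial D$. A non-constant holomorphic germ is framed on all small disks around its base point. A framed disk has a unique lift $\tu$ to $\tA$, obtained by dividing the functions $G_i\circ u$ by their greatest common divisor. The degree of this divisor is $\len(u):=\sum\nu_i\,E_i\cdot\tu$. The lifts of framed disks form a complex Hilbert manifold $\cY$, whose tangent space at $\tu$ consists of the holomorphic sections of $\tu^*T\tA$. The map $\tu\mapsto u$ is a continuous bijection onto the framed disks, but its inverse is not continuous in general.

\begin{defn}
A {\bf condition} on $D$ is a connected, locally closed complex submanifold $\cC\subset\cY$ of finite codimension. Its {\bf weight} is
\[
w(\cC):=\codim_\C\cC+K\cdot\tu\qquad(\tu\in\cC).
\]
A disk {\bf satisfies} $\cC$ if its lift lies in $\cC$.
\end{defn}

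We need the following examples. In each case we mean the connected components of the set described.
\begin{itemize}
\item The set $\cG_0$ of framed disks without zeros has weight $0$. Requiring also that the center maps to a given point $y\ne o$ gives weight $n$.
\item The framed disks whose only zero is the center, and with $E_i\cdot\tu=d_i$ for all $i$, have weight $\sum d_i(1+a_i)$.
\item In particular, say that such a disk has {\bf type $E$} if $E\cdot\tu=1$ and the other intersection numbers vanish. The set $\cG_E$ of these disks has weight $b$.
\end{itemize}

Let $u$ be framed by $(p,\phi)$. Let $\wind(u)$ be $1/\ell$ times the winding number of $(dp_1\wedge\dots\wedge dp_n)^{\otimes\ell}/\tau$ along $u|_{\partial D}$. It is locally constant in $u$. Consider the map $q(\tu):=p\circ u$ from an open subset of $\cY$ to $\cH^n$. Its derivative is induced by the bundle map $d(p\circ\pi)$, which is invertible near $\partial D$. So $dq$ is injective, and the dimension of its cokernel is the number of zeros of the determinant of this bundle map. By Lemma \ref{lem:chern},
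\begin{equation}\label{eq:coker}
\dim_\C\operatorname{coker}dq=\wind(u)+K\cdot\tu .
\end{equation}

The following proposition is what allows us to count curves in $A$.

\begin{prop}\label{prop:frontier}
Let $(\cG,w)$ be $(\cG_0,0)$ or $(\cG_E,b)$. There are countably many conditions of weight at least $w+1$ such that every framed disk in $\overline{\cG}\setminus\cG$ satisfies one of them. Here the closure is taken in $\cH^N$.
\end{prop}

\begin{proof}
As $\cH^N$ is second countable, it suffices to work near one disk $u$, framed by $(p,\phi)$. In Step 1 we write a neighborhood of $u$ as the product of a ball and a finite dimensional analytic set. In Step 2 we stratify this set, and in Step 3 we compute weights.

\smallskip
{\it Step 1}. Suppose that $\phi\circ u$ vanishes at $d$ points, counted with multiplicity. Let $P\subset\cH^n$ be the space of polynomial maps of degree less than $d$, so that $\cH^n=P\oplus(\phi\circ u)\cH^n$. For small $\theta\in\cH^n$ and $u'\in\cH^N$ near $u$, let $(\theta\cdot u')(z)$ be the image of $u'(z)$ under the time one flow of $\sum\theta_j(z)W_j$. This depends holomorphically on $(\theta,u')$. The derivative of $\theta\mapsto p\circ(\theta\cdot u)$ at $0$ is multiplication by $\phi\circ u$. By the inverse function theorem, $(\theta,\sigma)\mapsto\theta\cdot\sigma$ identifies a neighborhood of $(0,u)$ in
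\[
\cH^n\times\{\sigma\in\cH^N:\ p\circ\sigma\in p\circ u+P\}
\]
with a neighborhood of $u$ in $\cH^N$. The flows preserve $A$. They also lift to $\tA$ and fix $\pi^{-1}(o)$, so they preserve $\cG$.

Let $S$ be the set of $\sigma$ as above with image in $A$. Since $p|_A$ is a local biholomorphism along $u(\partial D)$, every loop $f$ close to $p\circ u|_{\partial D}$ lifts to a unique loop $p^{-1}(f)$ in $A$ close to $u|_{\partial D}$. The map $\sigma\mapsto p\circ\sigma$ identifies $S$ with the set of $f\in p\circ u+P$ near $p\circ u$ for which all negative Fourier coefficients of $p^{-1}(f)$ vanish. These coefficients are holomorphic functions of $f$. So $S$ is an analytic subset of an open set in $\C^{nd}$.

\smallskip
{\it Step 2}. The sets $\{\len\ge k\}\subset S$ are analytic. Indeed, some power $\phi^e$ lies in $\mathfrak a$. The algebras $\cH/(\phi^e\circ\sigma)$ form a holomorphic vector bundle over $S$, and $\len(\sigma)$ is the codimension in this algebra of the ideal generated by the $G_i\circ\sigma$. On a submanifold of $S$ where $\len$ is constant, the quotients by this ideal form a vector bundle. The greatest common divisor of the $G_i\circ\sigma$ is the characteristic polynomial of multiplication by $z$ on this bundle. So it varies holomorphically, and so does the lift $\widetilde\sigma$. Call such a submanifold, if connected, a {\bf stratum}. Every analytic subset of $S$ is a countable union of strata.

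The set $S\cap\cG$ has the form $Z\setminus Z'$ with $Z$ and $Z'$ analytic. For $\cG_0$, take $Z=S$ and $Z'=\{\len\ge1\}$. For $\cG_E$, take $Z'=\{\len\ge\nu+1\}$, and let $Z$ be the set where all $G_i\circ\sigma$ vanish to order at least $\nu$ at the center and their $\nu$th Taylor coefficients lie on the affine cone over $E\subset\mathbb P^M$. Hence the closure of $S\cap\cG$ is a union of irreducible components $S_1,S_2,\dots$ of $Z$, and $S_i\setminus\cG$ is an analytic set of dimension less than $\dim S_i$.

\smallskip
{\it Step 3}. Let $S'$ be a stratum. The lifts of the disks $\theta\cdot\sigma$, $\sigma\in S'$, give a holomorphic map to $\cY$. Compose it with $q$. The derivative of the composite is close to the restriction of the isomorphism
\[
\cH^n\times P\to\cH^n,\qquad(\dot\theta,\dot f)\mapsto(\phi\circ u)\dot\theta+\dot f,
\]
to $\cH^n\times TS'$. So the composite is an immersion of codimension $nd-\dim S'$. By (\ref{eq:coker}), the map to $\cY$ is an immersion of codimension $nd-\dim S'-\wind(u)-K\cdot\widetilde\sigma$. Its image is therefore a countable union of conditions of weight
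\begin{equation}\label{eq:weight}
nd-\wind(u)-\dim S' .
\end{equation}

Each $S_i$ contains a stratum of dimension $\dim S_i$ which is open in $S\cap\cG$. The disks obtained from it fill an open subset of $\cG$, so for this stratum (\ref{eq:weight}) equals $w$. The strata of $S_i\setminus\cG$ have smaller dimension, so they give weight at least $w+1$. By Step 1 they account for all of $\overline\cG\setminus\cG$ near $u$.
\end{proof}

\subsection{A boundary condition}\label{sub:bc}

Let $D$ be the unit disk. Fix a disk $u_0$ of type $E$ with image in $B_{1/2}$, framed by $(p,\phi)$, and put $f_0:=p\circ u_0$. By (\ref{eq:coker}), $dq$ maps the tangent space of the condition $\cG_E$ at $\tu_0$ isomorphically onto a closed subspace of $\cH^n$ of codimension $\wind(u_0)+b$. Choose a complex linear complement $V$ of this subspace.

Write a loop as $f=f_++f_-$, where $f_-$ collects the negative Fourier modes. Fix a small $\varrho>0$, and let $g\in\cH^n$ be close to $f_0$. A loop in $A$ {\bf satisfies the boundary condition $g$} if it equals $p^{-1}(f)$, as in Step 1 above, where $f_-$ is small and
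\begin{equation}\label{eq:bc}
f_+=g+v,\qquad v\in V,\quad|v|\le\varrho .
\end{equation}
Fix $\Lambda>0$ so that $\int\lambda\le\Lambda$ for all such loops.

\begin{lemma}\label{lem:unique}
Let $\varrho$ be small and let $g$ be close enough to $f_0$.
\begin{enumerate}
\item Exactly one disk $u_g$ of type $E$ satisfies the boundary condition $g$. It is regular and has $|v|<\varrho/2$.
\item Any other disk $u$ satisfying the boundary condition has $\sum d_i\nu_i<\nu$, where $d_i$ is the intersection multiplicity of $\tu$ with $E_i$ at the center.
\end{enumerate}
\end{lemma}

\begin{proof}
Any disk $u$ satisfying the boundary condition is close to $u_0$, so $\sum d_i\nu_i\le\len(u)\le\nu$. If $\sum d_i\nu_i=\nu$, the functions $(G_i\circ u)/z^\nu$ are close to $(G_i\circ u_0)/z^\nu$. Then $\tu$ is close to $\tu_0$, and so $u$ has type $E$. By the choice of $V$, the map from the condition $\cG_E$ to $\cH^n/V$ is a local biholomorphism at $\tu_0$. Both claims follow.
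\end{proof}

\section{Floer's Equation on the Singular Space}\label{sec:floer}

\subsection{The Hamiltonian}\label{sub:ham}

Define $X_H$ by $\omega(\cdot,X_H)=dH$, and define the action of a loop $\gamma$ to be $\int\gamma^*\lambda-\int H_t(\gamma)dt$. The non-constant $1$-periodic orbits of $h(r)$ correspond to Reeb orbits of period $h'(r)$ when $h'\ge0$, and have action $rh'(r)-h(r)$.

Let a contact form $\alpha$ and a small $\delta>0$ be given. Choose $\epsilon>0$ so that $\{r\le2\epsilon\}$ lies in the interior of $B_\delta$. The set of periods of $\alpha$ is closed and nowhere dense. So we can choose $k>\max(4\Lambda/\epsilon,\pi)$ and $\eta\in(0,k)$ such that $[k-\eta,k]$ contains no period. Choose $0<\epsilon_0<\eta\epsilon/4k$. Let $h$ be a smooth non-decreasing function such that
\begin{itemize}
\item $h=0$ on $[0,\epsilon_0]$, and $h''>0$ on $(\epsilon_0,1.01\epsilon_0)$;
\item $h'=k$ on $[1.01\epsilon_0,\epsilon]$;
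\item $h''\le0$ on $[\epsilon,\infty)$, and $h$ is constant on $[\epsilon+\epsilon_0,\infty)$.
\end{itemize}
Extend $h(r)$ to $A$ by this constant, which is at least $k(\epsilon-2\epsilon_0)\ge2\Lambda$. Orbits in $\{r\ge\epsilon\}$ have action at most
\[
(\epsilon+\epsilon_0)(k-\eta)-k(\epsilon-2\epsilon_0)<0 .
\]
Points of $\{r\le\epsilon_0\}$ have action $0$. The remaining orbits form a compact subset of the {\bf convex region} $\{\epsilon_0<r<1.01\epsilon_0\}$ and have positive action.

Let $H_t\ge0$ be a $C^2$-small time dependent perturbation of $h(r)$, compactly supported in the convex region, which makes all orbits there non-degenerate. We call them {\bf positive orbits}. There are finitely many, and they are exactly the $1$-periodic orbits of positive action.

\subsection{The moduli spaces}

Choose $\kappa>0$ with $B_\kappa\subset\{r<\epsilon_0\}$. Let $J_{s,t}$ be a family of $\omega$-compatible almost complex structures on $A\setminus\{o\}$. We require that it equals $J_0$ on $B_\kappa$, outside $B_\delta$, and everywhere when $s\ge1$. For $s\le0$ we require that it equals a family $J_t$ which is independent of $t$ on $\{r\le\epsilon_0\}$. Let $\beta(s)$ be non-increasing, equal to $1$ for $s\le0$ and to $0$ for $s\ge1$. With $t\in S^1=\R/\Z$, consider
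\begin{equation}\label{eq:floer}
\partial_su+J_{s,t}\big(\partial_tu-\beta(s)X_{H_t}\big)=0 .
\end{equation}
Where $u$ lies in $B_\kappa$, this just says that $u$ is a holomorphic map to $\C^N$. Put $\zeta=e^{2\pi(s+it)}$, and call $\zeta=0$ the {\bf center}. We identify $(-\infty,R]\times S^1$ with the punctured unit disk by $z=e^{-2\pi R}\zeta$.

\begin{defn}
Fix a large constant $R_0\ge3$.
\begin{itemize}
\item A {\bf Floer disk} is a pair $(R,u)$, where $R\ge R_0$ and $u:(-\infty,R]\times S^1\to A$ solves (\ref{eq:floer}), satisfies the boundary condition $g$ at $s=R$, and tends to a point of $B_{\kappa/2}$ as $s\to-\infty$.
\item A {\bf cap} is defined in the same way, except that $u$ tends to a positive orbit as $s\to-\infty$.
\item A {\bf plane} is a solution on $\R\times S^1$ of the $s$-independent equation for $(H_t,J_t)$, which tends to a point of $\{r<\epsilon_0\}$ as $s\to-\infty$ and to a positive orbit as $s\to+\infty$.
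\end{itemize}
Floer disks and planes extend over the center. A solution is {\bf clean} if it has no zeros except possibly the center. It has {\bf type $E$} if it is clean and has type $E$ on a small disk about the center. A zero is {\bf approximable} if, on every small disk around it, $u$ is a limit of disks without zeros.
\end{defn}

By the identity theorem, every solution has finitely many zeros, so it lifts to $\tA$. The function
\begin{equation}\label{eq:psi}
\psi:=\log\max(|u|,\delta)
\end{equation}
is subharmonic, because $u$ is holomorphic wherever $|u|>\delta$. Hence $|u|<1$. As $u$ is holomorphic on $[1,R]\times S^1$, the part $f_-$ of its projected boundary loop is $O(e^{-2\pi R})$. We choose $R_0$, independently of $\delta$, $H$ and $J$, so large that the smallness of $f_-$ required in Section \ref{sub:bc} is automatic, with room to spare.

For a Floer disk or a cap, Stokes' theorem gives
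\begin{equation}\label{eq:energy}
\iint|\partial_su|^2+\iint|\beta'(s)|\,H_t(u)=\int_{s=R}u^*\lambda-\mathcal A_-\le\Lambda ,
\end{equation}
where $\mathcal A_-\ge0$ is the limit of the action as $s\to-\infty$.

On each disk in the $\zeta$-plane with rational center and radius, fix a countable list of conditions. It contains the examples of Section \ref{sec:disks} (for the one point $y$ that we use) and the conditions of Proposition \ref{prop:frontier}. Consider solutions which satisfy given conditions from these lists on finitely many disjoint disks. We require that these disks contain all the zeros and are mapped into the interior of $B_\kappa$. Let $w$ be the sum of the weights.

\begin{prop}\label{prop:trans}
These solutions form regular moduli spaces of the following real dimensions, where $\gamma$ is the asymptotic orbit:
\[
\begin{array}{ll}
\text{holomorphic disks with boundary condition }g: & 2b-2w,\\
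\text{Floer disks:} & 2b-2w+1,\\
\text{caps:} & 2b-2w+1-n-\CZ(\gamma),\\
\text{planes modulo translation:} & n+\CZ(\gamma)-2w-1 .
\end{array}
\]
The first three statements hold for generic $g$, in the range $|v|<\varrho$, $R>R_0$. The last holds after a generic perturbation of $J_t$ in the convex region.
\end{prop}

This is proved in Appendix \ref{app}. By Proposition \ref{prop:frontier}, each approximable zero contributes at least $1$ to $w$.

\subsection{Confinement}

The next lemma keeps solutions away from the artificial boundaries $|v|=\varrho$ and $R=R_0$.

\begin{lemma}\label{lem:confine}
There are $\delta_0>0$ and a non-empty open set $U$ of boundary conditions such that the following holds for all $\delta\le\delta_0$, all $g\in U$, and all $H$ and $J$ as above.
\begin{enumerate}
\item Every clean Floer disk and every clean cap has $R>R_0+1$ and $|v|<\varrho/2$.
\item Every clean holomorphic disk with boundary condition $g$ and center in $B_\delta$ has $|v|<\varrho/2$.
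\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1}. Fix $g_0$ generic for holomorphic disks, applying Proposition \ref{prop:trans} with a slightly larger $\varrho$. Let $u$ be a holomorphic disk with boundary condition $g_0$ and $u(0)=o$, all of whose other zeros are approximable. We claim that $u=u_{g_0}$. If not, then by Lemmas \ref{lem:unique} and \ref{lem:choice} the center has weight greater than $b$. The other zeros have positive weight. So $u$ lies in a moduli space of negative dimension, which is impossible.

\smallskip
{\it Step 2}. Suppose that (1) fails for a sequence $(R_i,u_i)$ with $\delta_i\to0$ and $g_i\to g_0$. Outside $B_{\delta_i}$ the Hamiltonian is at least $2\Lambda$. By (\ref{eq:energy}), there is $s_i\in[0,1]$ such that $u_i$ maps at least half of the circle $s=s_i$ into $B_{\delta_i}$. The mean of the function (\ref{eq:psi}) over the circle at level $s$ is convex in $s$ and non-positive. At $s=s_i$ it is at most $\frac12\log\delta_i$. Since $R_i\ge3$, it is at most $\frac16\log\delta_i$ for $1\le s\le2$. The maps $u_i$ are holomorphic and bounded on $[1,R_i]\times S^1$. By Montel's theorem, it follows that $u_i\to o$ locally uniformly on $(1,\liminf R_i)\times S^1$.

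Pass to a subsequence with $v_i\to v$. If $R_i$ had a bounded subsequence, then all Fourier coefficients of $p\circ u_i(R_i,\cdot)$ would tend to $0$ along it. This is impossible, since $g_0+v$ is close to $f_0\ne0$. So $R_i\to\infty$.

In the coordinate $z$, the maps $u_i$ now converge away from $0$ to a holomorphic disk $u$ with boundary condition $g_0$. The mean of $u_i$ over a circle in $[1,R_i]\times S^1$ does not depend on the circle, and it tends to $o$. Hence $u(0)=o$. The other zeros of $u$ are approximable because the $u_i$ are clean. By Step 1 we have $u=u_{g_0}$, so $|v_i|<\varrho/2$ for large $i$. This is a contradiction.

If (2) fails along a sequence, we get a limit $u$ with the same properties directly, and the same contradiction.
\end{proof}

From now on we take $\delta\le\delta_0$, then choose $H$ and $J$, and then choose a generic $g\in U$.

\begin{lemma}\label{lem:large}
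There is $R_1$ with the following property. For $R\ge R_1-1$ there are no caps, and the Floer disks are exactly the holomorphic disks with boundary condition $g$ and center in $B_{\kappa/2}$. All of them map $\{s\le1\}$ into the interior of $B_\kappa$.
\end{lemma}

\begin{proof}
By the Cauchy estimates, the length of the loop $u(R/2,\cdot)$ tends to $0$ uniformly as $R\to\infty$. So does its action. As in (\ref{eq:energy}), this action bounds both $\mathcal A_-$ and the energy of $u$ on $\{s\le R/2\}$. This excludes caps.

Suppose that a Floer disk reaches $\partial B_\kappa$ on $\{s\le R/2\}$. Then this part of it crosses the shell $\kappa/2\le|u|\le\kappa$, where it is holomorphic, and it has a very short boundary. The monotonicity formula in $\C^N$ bounds its energy below by a positive constant depending only on $\kappa$. So this does not happen for large $R$, and $u$ is holomorphic everywhere. Conversely, for large $R$ the Cauchy estimates show that each holomorphic disk in the statement maps $\{s\le1\}$ into the interior of $B_\kappa$. It therefore solves (\ref{eq:floer}).
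\end{proof}

\subsection{Compactness}

Let $\cM_E$ be the space of Floer disks of type $E$ with $R\le R_1$. If $b=n$ and $y\in B_{\kappa/2}\setminus\{o\}$, let $\cM_y$ be the space of clean Floer disks with center $y$ and $R\le R_1$. By the results above, these are $1$-manifolds whose boundary is the set of holomorphic disks at $R=R_1$. In particular, $\partial\cM_E$ is the single point $u_g$.

\begin{prop}\label{prop:compact}
Let $\cM$ be $\cM_E$ or $\cM_y$. Every sequence in $\cM$ has a subsequence which either converges in $\cM$, or converges in Floer's sense to a plane, followed by finitely many cylinders joining positive orbits, followed by a cap. In the second case the cap is asymptotic to an orbit $\gamma$ with
\begin{equation}\label{eq:bound}
\CZ(\gamma)\le2b-n+1 .
\end{equation}
The zeros of the cap, and those of the plane other than its center, are approximable. Near its center the plane is a limit of disks of type $E$, or has center $y$, respectively.
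\end{prop}

\begin{proof}
Extend $J$ to $\C^N$, using $J_0$ on the normal bundle of $A$. Extend $H$ so that $dH$ vanishes on this bundle. This is possible because $J=J_0$ and $H=0$ near $o$. Our maps then solve Floer's equation in the exact symplectic manifold $\C^N$, with bounded image and energy. So there is no bubbling. At the boundary, $v$ ranges over a compact set and $f_-$ is bounded in every norm. Hence a subsequence $(R_i,u_i)$ converges on compact sets to a solution $(R,u)$. By Lemma \ref{lem:confine} it has $R\ge R_0+1$ and $|v|\le\varrho/2$. Its zeros on the cylinder are approximable. Let $s_i$ be the first value of $s$ at which $u_i(s,\cdot)$ meets $\partial B_\kappa$, or $s_i=0$ if there is no such negative value.

Suppose that $s_i$ is bounded. Then the convergence extends over the center, and $u$ is a Floer disk. If $u\notin\cM$, then Proposition \ref{prop:frontier} puts it in a moduli space with $w\ge b+1$. This has negative dimension, so $u\in\cM$. The lifts converge too, as in the proof of Lemma \ref{lem:unique}.

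Otherwise we may assume that $s_i\to-\infty$. The translates $u_i(s+s_i,t)$ subconverge to a solution on $\R\times S^1$, and again the convergence extends over the center. The limit has the same center as the $u_i$ and meets $\partial B_\kappa$, so it has positive energy. The action is non-decreasing in $s$. It is therefore bounded below by a positive constant on all loops $u_i(s,\cdot)$ with $s-s_i$ large and $s\le0$. So only positive orbits can occur as limits. They are non-degenerate, and the usual compactness theorem \cite{Sal} gives the stated broken limit, with $u$ as the cap. The cap lies in a moduli space with $w\ge0$ whose dimension must be non-negative. This gives (\ref{eq:bound}).
\end{proof}

\section{Bounding the Minimal Discrepancy from Below}\label{sec:below}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
A compact $1$-manifold cannot have exactly one boundary point. So $\cM_E$ is not compact, and by Proposition \ref{prop:compact} the Hamiltonian $H$ has a positive orbit satisfying (\ref{eq:bound}).

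Keep $h$ fixed and let the perturbation $H_t-h(r)$ tend to $0$. A subsequence of the resulting orbits converges to a non-constant orbit of $h(r)$ in the convex region. Let $\Psi$ be the linearized flow along it. Then $\mu^-(\Psi)\le2b-n+1$ by lower semicontinuity.

This orbit lies over a Reeb orbit $\gamma$ of $\alpha$. The path $\Psi$ is the direct sum of the linearized Reeb flow on $\xi_A$ and a shear in the plane spanned by $\partial_r$ and the Reeb field. Since $h''>0$, the shear has index $\frac12$ and a one dimensional fixed space, so its $\mu^-$ is $0$. Therefore
\[
\lSFT(\gamma)=\mu^-(\Psi)+n-3\le2b-2=2a_E .
\]
If $\md(A)\ge-1$, then $a_E=\md(A)$ and we are done. Otherwise $a_E<-1$. The mean index of $\gamma$ is at most $\mu^-(\Psi)+n-1=\lSFT(\gamma)+2$, which is negative. So the indices of the iterates of $\gamma$ tend to $-\infty$.
\end{proof}

Theorem \ref{thm:main} follows by combining this with (\ref{eq:easy}).

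\begin{proof}[Proof of Corollary \ref{cor:klt}]
A numerically $\Q$-Gorenstein singularity with $\md>-1$ is $\Q$-Gorenstein \cite[Corollary 5.17]{BFFU}, and hence log terminal. Numerically log canonical means $\md\ge-1$. This proves the first statement. Log terminal singularities are rational, so their links have $H^1(L_A;\Q)=0$. Both hypotheses of Theorem \ref{thm:main} then pass to any Milnor filling of the link. Replacing a filling by its complex conjugate reverses the coorientation and preserves discrepancies. So we may assume that the contactomorphism preserves coorientations, and the second statement follows.
\end{proof}

\begin{remark}
We have kept the hypothesis $H^1(L_A;\Q)=0$ in Theorem \ref{thm:main} only so as to quote (\ref{eq:easy}) as published. In its proof \cite[Theorem 5.16]{McL}, the trivialization enters only through its winding numbers about the $E_i$. By Lemma \ref{lem:chern} these are the same for all $\tau$. So that proof, together with Theorem \ref{thm:upper}, gives the equality for every $\tau$ without this hypothesis. We do not use this below.
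\end{remark}

\section{Milnor Fillings of the Standard Sphere}\label{sec:sphere}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
The link satisfies the hypotheses of Theorem \ref{thm:main}. Comparing with $\C^n$ gives $\md(A)=n-1$, so $b=n$. In Step 1 we choose a contact form with only one relevant orbit. In Step 2 we factor the count of holomorphic disks centered at a point $y$, and in Step 3 we show that this count is $1$. In Step 4 we deduce smoothness.

\smallskip
{\it Step 1}. Let $c=(0,3,0,\dots,0)\in\C^n$. Choose $A_2,\dots,A_n\ge100$ such that $1,A_2,\dots,A_n$ are rationally independent, and put
\[
\Omega:=\Big\{|z_1|^2+\sum_{j\ge2}\frac{|z_j-c_j|^2}{A_j}\le1\Big\}.
\]
This ellipsoid contains the ball of radius $1$ about $c$ and the ball of radius $\frac12$ about $0$, and these two balls are disjoint. The Liouville form of $\C^n$ restricts to a contact form on $\partial\Omega$. Transport it to a contact form $\alpha$ on $L_A$; the coorientations can be matched by complex conjugation. Then $\{0<r\le2\epsilon\}\subset A$ is identified with $\sqrt{2\epsilon}\,\Omega\setminus\{0\}$, preserving Liouville forms. The complex structure $J_{\mathrm{std}}$ of $\C^n$ is in general unrelated to $J_0$ under this identification.

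The Reeb orbits of $\alpha$ are non-degenerate. The shortest has period $\pi$ and index $n+1$, and all others have index at least $n+3$. Choose $H$ as in \cite{CFHW}, so that a Reeb orbit of index $\mu$ gives two positive orbits, of indices $\mu$ and $\mu+1$, the first having smaller action. Then exactly one positive orbit $\gamma$ has $\CZ(\gamma)\le n+1$. Its index is $n+1$, and its action is smaller than that of any other positive orbit. If the perturbation is small, this action is less than $\frac{65}{64}\pi\epsilon_0$, since before perturbation it is at most $1.01\pi\epsilon_0$.

Let $B'\subset\C^n$ be the ball of radius $\sqrt{\epsilon_0}/4$ about $0$. Choose $\kappa$ so that $B_\kappa\setminus\{o\}$ lies in the interior of $B'$. Choose $J_t$ equal to $J_{\mathrm{std}}$ on $\{r\le\epsilon_0\}\setminus B'$, of contact type near $r=2\epsilon_0$, and generic in the convex region. Fix $y\in B_{\kappa/2}\setminus\{o\}$, and a path in $\{0<r<\epsilon_0\}$ from $y$ to $y_1:=\sqrt{\epsilon_0}\,c$. These are fixed before the generic choices of $J_t$ and $g$.

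\smallskip
{\it Step 2}. Consider a broken limit in Proposition \ref{prop:compact}. By (\ref{eq:bound}) the cap is asymptotic to $\gamma$. Since $\gamma$ has least action among positive orbits, there are no cylinders, and the plane is also asymptotic to $\gamma$.

Clean caps at $\gamma$ form a moduli space of dimension $0$. So do the planes at $\gamma$ of type $E$, and the clean planes at $\gamma$ with center $y$, modulo translation. By Proposition \ref{prop:frontier}, an extra zero or a degenerate center lowers the dimension by at least $2$. So the cap and the plane in the broken limit belong to these three spaces. The argument of Proposition \ref{prop:compact} also shows that the three spaces are finite. Indeed, a plane at $\gamma$ cannot break for action reasons, and a cap at $\gamma$ cannot break because no other orbit carries a cap.

Conversely, Floer's gluing theorem \cite{Sal}, applied to the lifts to $\tA$, shows that each such pair of a plane and a cap is the limit of exactly one end of $\cM_E$ or $\cM_y$. Here the glued solutions are clean, and have type $E$ in the first case, because their lifts are close to those of the pair. They satisfy $|v|<\varrho$ and $R_0<R<R_1$ by Lemmas \ref{lem:confine} and \ref{lem:large}.

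We orient all the moduli spaces coherently as in \cite{FH}. The boundary condition and the constraints at the center are complex linear. So the determinant line of a Floer disk is oriented by deforming its operator to a complex linear one. In particular, all boundary points of $\cM_E$ and $\cM_y$ at $R=R_1$ have the same sign. Up to an overall sign, the sign of a broken end is the product of the signs of its plane and its cap.

Let $F\in\Z$ be the signed count of clean caps at $\gamma$. Let $e_E,e_y\in\Z$ be the signed counts of the two kinds of planes. Let $m$ be the number of holomorphic disks without zeros which have center $y$ and boundary condition $g$. Counting the boundary points of the compactifications of $\cM_E$ and $\cM_y$ gives
\[
1=|F\,e_E|,\qquad m=|F\,e_y| .
\]
Hence $|F|=1$ and $m=|e_y|$.

\smallskip
{\it Step 3}. We show that $|e_y|=1$. Move the center along the chosen path from $y$ to $y_1$. The clean planes at $\gamma$ with center on the path form a $1$-manifold modulo translation. It is compact: there is no breaking, for action reasons, and limits with zeros have negative dimension. Therefore $e_y=e_{y_1}$.

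A plane at $\gamma$ stays in $\{r\le2\epsilon_0\}$, by the integrated maximum principle \cite[Lemma 7.2]{AS}. Suppose that it has center $y_1$. By the monotonicity formula, its area in the ball of radius $\sqrt{\epsilon_0}$ about $y_1$ is at least $\pi\epsilon_0$. If it also meets $B'$, then it passes through a point at distance $\frac38\sqrt{\epsilon_0}$ from $0$. The ball of radius $\frac18\sqrt{\epsilon_0}$ about that point contributes a further area of at least $\pi\epsilon_0/64$. But the energy of the plane is the action of $\gamma$, which is less than $\frac{65}{64}\pi\epsilon_0$. So the plane avoids $B'$.

The same estimates hold in $\C^n$, if we extend $J_t$ by $J_{\mathrm{std}}$ over $B'$ and extend $H$ linearly in $r$ beyond $r=2\epsilon_0$. Hence $e_{y_1}$ equals the signed count of planes in $\C^n$ through $y_1$ which are asymptotic to $\gamma$. That count is the image of the generator $\gamma$ under the connecting map
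\[
SH^+_{n+1}(\Omega;\Z)\longrightarrow H_{2n}(\Omega,\partial\Omega;\Z)=\Z
\]
of symplectic homology. This map is onto because $SH_*(\Omega;\Z)=0$ \cite{FHW,Vit}. So $|e_{y_1}|=1$, and $m=1$.

\smallskip
{\it Step 4}. Consider the $v\in V$ with $|v|<\varrho$ for which the loop $p^{-1}(g+v)$ bounds a holomorphic disk $u^v$. As in the proof of Proposition \ref{prop:frontier}, they form an analytic set, on which $u^v$ depends holomorphically on $v$. The disks with a zero form an analytic subset. Its complement $T^\circ$ is a manifold of complex dimension $b=n$, by Proposition \ref{prop:trans}. So the closure $T$ of $T^\circ$ in $\{|v|<\varrho\}$ is a reduced analytic space of pure dimension $n$.

Let $B$ be the interior of $B_\delta$, and let $\mathrm{ev}(v):=u^v(0)$. By Lemma \ref{lem:confine}(2), the preimage $T_B$ of $B$ in $T$ lies in $\{|v|\le\varrho/2\}$. Hence $\mathrm{ev}:T_B\to B$ is proper. Its fibers are compact analytic subsets of $V$, so it is finite. A disk in $T\setminus T^\circ$ with center $y$ would have an approximable zero, and so would lie in a moduli space of negative dimension. Thus the fiber over $y$ consists of the $m=1$ disks of Step 2, and $\mathrm{ev}$ is a local biholomorphism there. So $\mathrm{ev}$ has degree one. Since $B$ is connected and normal, $\mathrm{ev}:T_B\to B$ is an isomorphism.

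For $x\in B$ let $u_x$ be the disk with center $x$, and put $\Phi_z(x):=u_x(z)$. This is holomorphic in $(z,x)$, takes values in $A$, and $\Phi_0$ is the inclusion. For small $z$, the map $d\Phi_z$ from the Zariski tangent space $T_oA$ to $\C^N$ is therefore injective. The disk $u_o$ is not constant, so for small $z\ne0$ the point $\Phi_z(o)$ is a smooth point of $A$. The image of $d\Phi_z$ lies in the tangent space at that point. Hence $\dim T_oA\le n$, and $A$ is smooth at $o$.
\end{proof}

\appendix

\section{Transversality}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:trans}]
There are countably many moduli spaces, so it suffices to treat one. Let the conditions be $\cC_j$, on disjoint disks $D_j$. We work with the lifts $\tu$, which solve a Floer equation on the manifold $\tA$. Near the $D_j$ and the center, this is a Cauchy--Riemann equation. Let $\mathbf D$ be the linearized operator on $W^{2,2}$ sections.

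\smallskip
{\it Step 1: indices}. The linearized boundary condition is $(dp(\xi)|_{\partial D})_+\in V$. If $V$ were $0$, this would say that $dp(\xi)$ extends holomorphically to the exterior of $D$ and vanishes at infinity. So the problem is Fredholm. By Riemann--Roch and Lemma \ref{lem:chern}, its real index on a disk is
\[
2\big(\dim_\C V-\wind(u_0)-K\cdot\tu\big)=2b-2K\cdot\tu .
\]
For a plane, the usual index formula and Lemma \ref{lem:chern} give $n+\CZ(\gamma)-2K\cdot\tu$. By additivity, the index for a cap is $2b-n-\CZ(\gamma)-2K\cdot\tu$. Imposing the conditions subtracts $2\sum\codim_\C\cC_j$. As the $D_j$ contain all zeros, this replaces $K\cdot\tu$ by $w$. Varying $R$ adds $1$, and dividing by translation subtracts $1$. This gives the stated dimensions.

\smallskip
{\it Step 2: domains with boundary}. Drop the boundary condition. Suppose that $\chi$ is a functional on the target of $\mathbf D$, that $\chi'$ is a functional on sections over $\bigcup D_j$, and that $\chi(\mathbf D\xi)=\chi'(\xi)$ for all $\xi$. Then $\chi$ solves the adjoint equation outside $\bigcup D_j$. Since $\xi$ is unconstrained at the boundary, $\chi$ remains a solution when extended by zero across it. By unique continuation, $\chi$ is supported in $\bigcup D_j$.

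If $\chi'=0$, the same argument gives $\chi=0$. The range of $\mathbf D$ has finite codimension by Step 1, so $\mathbf D$ is onto. The solutions with free boundary therefore form a Hilbert manifold.

If $\chi'$ vanishes on $\ker\mathbf D$, then such a $\chi$ exists. Since $\chi$ is supported in $\bigcup D_j$, the functional $\chi'$ vanishes on all sections which are holomorphic near $\bigcup D_j$. These are dense in the tangent space to the product of the spaces $\cY$ for the $D_j$. So restriction to the $D_j$ has a derivative with dense image, and is transverse to the finite codimensional submanifold $\prod\cC_j$.

The solutions with free boundary satisfying the conditions thus form a separable Hilbert manifold. The map from it to $\cH^n/V$ which sends $u$ to the class of $(p\circ u|_{\partial D})_+$ is Fredholm, with the index found in Step 1. The Sard--Smale theorem finishes this case.

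\smallskip
{\it Step 3: planes}. Now let $J_t$ vary in the convex region, and include its variations in the domain of $\mathbf D$. By \cite[Theorem 4.3]{FHS}, applied in $\C^N$, the points $(s,t)$ with $\partial_su\ne0$, with $u(s,t)$ different from both asymptotic values, and with $u(s,t)\notin u(\R\setminus\{s\},t)$ form an open dense set. For large $s$ the plane lies in the convex region. As in the proof of \cite[Theorem 5.1]{FHS}, a functional $\chi$ as in Step 2 must vanish at these points when $s$ is large. By unique continuation it is again supported in $\bigcup D_j$. The rest of Step 2 applies, with the Sard--Smale theorem used for the projection to the space of $J_t$. The same argument shows that evaluation at the center is a submersion on the universal moduli space. This gives regularity also when the center is constrained to a path, or to its endpoints, as needed in Section \ref{sec:sphere}.
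\end{proof}

\end{document}
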